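\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title[Planar Burgers equation]{The planar Burgers equation need not have a vanishing viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the vector Burgers equation in two space dimensions, without force and without the assumption that the velocity is a gradient. We construct a smooth compactly supported initial condition for which the solutions have no limit, even in the sense of distributions, when the viscosity tends to zero. Different sequences of viscosities lead to a continuum of different limits. On the torus, smooth initial conditions without a limit are dense in the uniform norm.
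\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the limit $\nu\searrow0$ in the Burgers equation
\begin{equation}\label{burgers}
\left\{\begin{array}{ll}
\partial_tu+(u\cdot\nabla)u=\nu\Delta u,&t>0,\ x\in\mathcal O,\\
u(0,x)=u_0(x),&x\in\mathcal O,
\end{array}\right.
\end{equation}
where $\mathcal O=\R^2$ or $\mathcal O=\mathbb T^2$, and $u$ takes values in $\R^2$. The initial condition is smooth and independent of $\nu$, but it need not be a gradient.

For gradient data, in any dimension, the transformation of Hopf \cite{Hopf} and Cole \cite{Cole} solves the equation, and the limit exists for all times. This limit is the object studied in the theory of Burgers turbulence, see \cite{FB,BK}. In dimension one every velocity is a gradient, and the convergence is now understood in fine detail, including the birth of a shock \cite{CG,WYZ}. Bec and Khanin \cite{BK} ask what becomes of the theory for non-potential flows. The first thing to decide is whether the limit exists, and the plane is the lowest dimension in which this question arises.

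Much less is known for such flows. Kiselev and Ladyzhenskaya \cite{KL} obtained global solutions for $\nu>0$ from the maximum principle. Brze\'zniak, Goldys and Neklyudov \cite{BGN} extended this argument to the stochastic equation. On the torus their bound is uniform in $\nu$, and they pass to the limit in the gradient case. For general data, Ton \cite{Ton} and Ohashi and Shamarova \cite{OS} proved convergence on a short time interval, before shocks appear. For strictly hyperbolic systems in one dimension with data of small variation, conservative or not, the limit exists by the theorem of Bianchini and Bressan \cite{BB}. The inviscid part of \eqref{burgers} is symmetric hyperbolic, but not strictly hyperbolic. Non-convergence is known for linear transport equations with specially designed rough velocity fields \cite{CCS,HT}. In \eqref{burgers} nothing rough can be prescribed, so any such mechanism has to be produced by the flow.

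We show that the limit need not exist. Theorem \ref{thm:plane} gives $u_0\in C_c^\infty(\R^2,\R^2)$ for which the solutions $u^\nu$ have a continuum of distinct limit points as $\nu\searrow0$. Corollary \ref{cor:torus} shows that on the torus every smooth initial condition can be approximated uniformly by smooth ones for which convergence fails within an arbitrarily short time.

The idea we take from \cite{KL,BGN} is that all components of $u$ solve the same linear scalar equation, so that the maximum principle and the Feynman--Kac formula give information independent of $\nu$. In \cite{BGN} this is used after subtracting an Ornstein--Uhlenbeck process. We subtract a shear flow instead, and obtain a one-dimensional system whose particles move on parabolas. The maximum principle applies to all three coefficients of the parabola, and this is enough to follow every subsequential limit through its shocks.

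In this system a shock can lose its strength and open into a rarefaction fan. At that moment it reads the velocity next to it and spreads the value over the whole fan. A larger shock which later crosses the fan is displaced by an amount proportional to that value. We place infinitely many such stages in one smooth initial condition. In every limit the suitably normalised positions $\vartheta_k$ of the shocks then satisfy
\begin{equation}\label{intro}
\vartheta_k=\omega_k-kA_k\sin\vartheta_{k+1}+O(1),
\end{equation}
where $A_k$ is bounded above and below by positive constants and the phases $\omega_k$ are parameters of the initial condition. Hence arbitrarily deep stages control the first one, and Baire's theorem completes the proof.

Several ingredients are borrowed. Plane waves on a shear are classical for the Navier--Stokes equation, see \cite{CC}. Section \ref{sec:char} combines the generalised characteristics of Dafermos \cite{Daf} with the stochastic approach of Fleming \cite{Fle} to Hamilton--Jacobi equations. The picture of errors climbing from infinitely small scales in finite time goes back to Lorenz \cite{Lor}, and Mailybaev and Raibekas \cite{MR} realised it in a discrete model by a chaotic map acting across scales.

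\section{Setting of the problem and auxiliary results}
We write $C_b^\infty$ for the space of smooth functions with all derivatives bounded. Together with \eqref{burgers} we consider the following system for $W=(v,q):[-1,1]\times\R\to\R^2$:
\begin{equation}\label{red}
LW=0,\qquad L=\partial_t+a\,\partial_x-\nu\kappa(t)\partial_x^2,\qquad a=v+2tq .
\end{equation}
Here $\kappa$ is smooth, $1\le\kappa\le2$, and the initial condition $W_0$ is given at $t=-1$. Periodic functions are regarded as functions on the plane. The next result is standard, see \cite{KL,BGN}, and we recall the argument for the sake of the gradient bound.

\begin{proposition}\label{prop:wp}
Let $u_0\in C_b^\infty$, $|u_0|\le H$ and $\nu>0$. Then \eqref{burgers} has a unique global solution whose derivatives are bounded on bounded time intervals. It takes values in the closed convex hull of the range of $u_0$, and
\begin{equation}\label{grad}
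\|\nabla u(t)\|_\infty\le2\|\nabla u_0\|_\infty+CH^2/\nu .
\end{equation}
For fixed $\nu$ and $t$, the map $u_0\mapsto u(t)$ is continuous in the uniform norm. The same holds for \eqref{red} on $[-1,1]$.
\end{proposition}
\begin{proof}
A local solution is given by the contraction principle. Every linear functional of $u$ is annihilated by $\partial_t+u\cdot\nabla-\nu\Delta$, so the maximum principle gives the statement on the convex hull. Let $G$ be the supremum of $|\nabla u|$ up to time $t$. Duhamel's formula over a time interval of length at most $\tau$ gives
\[
G\le\max\{\|\nabla u_0\|_\infty,\ CH(\nu\tau)^{-1/2}\}+CH(\tau/\nu)^{1/2}G .
\]
Taking $\tau=c\nu/H^2$ with $c$ small we get \eqref{grad}, and the solution is global. If $\tilde u$ is another solution, then $Y=|u-\tilde u|^2$ satisfies
\begin{equation}\label{diff}
(\partial_t+\tilde u\cdot\nabla-\nu\Delta)Y\le2|\nabla u|Y .
\end{equation}
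This gives uniqueness and continuity. The proof for \eqref{red} is identical.
\end{proof}

\begin{lemma}\label{lem:loc}
There is an absolute constant $C_0\ge1$ with the following property. Let $u^\nu$ be as in Proposition \ref{prop:wp}. Let $\tilde u^\nu$ be smooth solutions of the same equation on $[0,T]\times\bar B(x_0,r)$, with $|\tilde u^\nu|\le H$ and $\tilde u^\nu(0)=u_0$ on this ball. If $r>C_0HT$, then
\[
\sup_{t\le T}|u^\nu(t,x_0)-\tilde u^\nu(t,x_0)|\to0\quad\text{as }\nu\searrow0,
\]
at a rate independent of $x_0$.
\end{lemma}
\begin{proof}
For small $\nu$, \eqref{grad} gives $2|\nabla u^\nu|\le C_1H^2/\nu$ with $C_1$ absolute. The function
\[
4H^2e^{(C_1+2)H^2t/\nu}\sum_{j=1,2}\sum_\pm\exp\Big(\frac H\nu\big(\pm(x-x_0)_j-r/2\big)\Big)
\]
is then a supersolution of \eqref{diff}. It dominates $Y$ on the parabolic boundary of the square with centre $x_0$ and side $r$, hence inside. It remains to evaluate it at $x_0$ and to take $C_0=2(C_1+2)$.
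\end{proof}

\begin{lemma}\label{lem:red}
Let $0<\beta\le1$ and let $(v,q)$ solve \eqref{red} with $\kappa=1+\beta^2t^2$. Then
\begin{equation}\label{U}
U(t,x)=\big(v(t,\theta)+tq(t,\theta)-\beta x_2,\ \beta^{-1}q(t,\theta)\big),\qquad\theta=x_1+\beta tx_2,
\end{equation}
solves $\partial_tU+(U\cdot\nabla)U=\nu\Delta U$ on $[-1,1]\times\R^2$.
\end{lemma}
\begin{proof}
We have $(\partial_t+U\cdot\nabla)\theta=v+2tq$ and $|\nabla\theta|^2=\kappa$. Therefore $\partial_t+U\cdot\nabla-\nu\Delta$ acts on functions of $(t,\theta)$ as $L$. It maps $U_2$ to $0$ and $U_1$ to $q-\beta U_2=0$.
\end{proof}

\section{The characteristics of a limit solution}\label{sec:char}
Let $\nu_n\to0$, and let $W^n=(v^n,q^n)$ solve \eqref{red} with viscosity $\nu_n$. We assume that the initial conditions $W_0^n\in C_b^\infty$ converge uniformly to a smooth function $W_0$, that $v_0^n$ is nonincreasing and that $q_0^n$ is nondecreasing.

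The derivative in $x$ of either component solves $\partial_tg+\partial_x(a^ng)=\nu_n\kappa\,\partial_x^2g$, so the monotonicity is preserved. Thus $W^n$ is bounded in $L^\infty$ and in variation, and by \eqref{red} it is equicontinuous in time with values in $L^1_{loc}$. Passing to a subsequence, we assume that
\[
W^n\to W=(v,q)\quad\text{in }C([-1,1];L^1_{loc}(\R)).
\]
We call $W$, together with this sequence, a \emph{limit solution}.

Since $La^n=2q^n$, the function $a=v+2tq$ is a weak solution of
\begin{equation}\label{balance}
\partial_ta+\partial_x(a^2/2)=2q .
\end{equation}
Put $Q^n(t,x)=2\int_0^xq^n(t,y)\,dy$. There is a unique $\psi^n$ with $\psi^n(-1,0)=0$, $\partial_x\psi^n=a^n$ and
\[
\partial_t\psi^n+\tfrac12(a^n)^2=Q^n+\nu_n\kappa\,\partial_xa^n .
\]
The functions $Q^n$ converge locally uniformly to a limit $Q$. Testing the equation with a fixed bump function in $x$, we see that $\psi^n$ converges locally uniformly as well. Its limit $\psi$ is locally Lipschitz, $\partial_x\psi=a$, and $\partial_t\psi+a^2/2=Q$ almost everywhere. By mollification and Jensen's inequality, every Lipschitz curve $\gamma$ satisfies
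\begin{equation}\label{action}
\psi(t,\gamma(t))-\psi(s,\gamma(s))\le\int_s^t\big(\tfrac12\dot\gamma^2+Q(r,\gamma)\big)\,dr,\qquad s<t .
\end{equation}
A \emph{characteristic} ending at $(t,x)$ is a Lipschitz curve on $[-1,t]$ with $\gamma(t)=x$ for which \eqref{action} is an equality with $s=-1$, and hence on every subinterval. The points $\gamma(s)$, for all such $\gamma$, are called the \emph{$s$-feet} of $(t,x)$.

To each $(t,x)$ we attach the polynomial
\[
P^n_{t,x}(r)=\alpha^n+v^nr+q^nr^2,\qquad\alpha^n=x-tv^n-t^2q^n .
\]
It satisfies $P^n_{t,x}(t)=x$ and $(P^n_{t,x})'(t)=a^n(t,x)$. The basic observation is that $L\alpha^n=0$, so that $L$ annihilates all three coefficients. For a polynomial $P=\alpha+vr+qr^2$ we write $W(P)=(v,q)$.

Let $K(t,x)$ be the set of all limit points of sequences $P^n_{t_n,x_n}$ with $(t_n,x_n)\to(t,x)$. It is compact and nonempty, and $K$ has a closed graph. Every $P\in K(t,x)$ satisfies $P(t)=x$. The one-sided limits $W(t,x\pm)$ are of the form $W(P)$ with $P\in K(t,x)$.

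\begin{proposition}\label{prop:char}
\begin{enumerate}
\item[(a)] Every point is the endpoint of a characteristic. Initial arcs and uniform limits of characteristics are characteristics. If a characteristic ends at a point of another one, then their concatenation is a characteristic.
\item[(b)] Let $\gamma$ be a characteristic on $[-1,t]$, $t>-1$. Then $\dot\gamma$ is Lipschitz and, almost everywhere,
\[
2q(s,\gamma(s)-)\le\ddot\gamma(s)\le2q(s,\gamma(s)+).
\]
For every $s$ there is $P\in K(s,\gamma(s))$ with $\dot\gamma(s)=P'(s)$. If $-1<s<t$, then $a(s,\cdot)$ has no jump at $\gamma(s)$, and all characteristics that reach $(s,\gamma(s))$ have the same velocity there.
\item[(c)] If $s<t$, then $K(t,x)$ is contained in the convex hull of the sets $K(s,x')$, where $x'$ runs over the $s$-feet of $(t,x)$. Moreover, $K(-1,x)$ consists of the single polynomial determined by $W_0(x)$.
\item[(d)] If $\gamma_1,\gamma_2$ end at the same point $(t,x)$ and $\gamma_1(s)<\gamma_2(s)$, then
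\[
\gamma_2(s)-\gamma_1(s)\le(t-s)\big(\dot\gamma_1(s)-\dot\gamma_2(s)\big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(t_n,x_n)\to(t,x)$. Let $X^n$ be the diffusion associated with $L$, run backwards in time from $(t_n,x_n)$, and put
\[
\gamma^n(s)=x_n-\int_s^{t_n}a^n(r,X^n_r)\,dr .
\]
The paths $\gamma^n$ are uniformly Lipschitz, and $\mathbb E\sup_s|X^n_s-\gamma^n(s)|\le C\sqrt{\nu_n}$. We have $LP^n=0$ and $L\psi^n=(a^n)^2/2+Q^n$, so It\^o's formula gives
\begin{gather}
P^n_{t_n,x_n}=\mathbb E\,P^n_{s,X^n_s},\label{FK}\\
\psi^n(t_n,x_n)=\mathbb E\Big[\psi^n(-1,\gamma^n(-1))+\int_{-1}^{t_n}\big(\tfrac12(\dot\gamma^n)^2+Q^n(r,\gamma^n)\big)\,dr\Big]+O(\sqrt{\nu_n}).\label{control}
\end{gather}
Along a subsequence, $X^n$ and $\gamma^n$ converge in law to a random Lipschitz curve ending at $(t,x)$. By \eqref{control}, lower semicontinuity and \eqref{action}, this curve is almost surely a characteristic. This proves existence. The rest of (a) follows from the additivity and lower semicontinuity of the integral in \eqref{action}.

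Apply a linear functional to \eqref{FK}, and use Skorokhod's representation and Fatou's lemma. The value of the functional at a limit point of $P^n_{t_n,x_n}$ is at most its maximum over the sets $K(s,x')$ in (c). The union of these sets is compact, so (c) follows. For $t=-1$ we use \eqref{FK} with $s=-1$.

A characteristic minimises the integral in \eqref{action} among curves with the same endpoints. Variations of one sign give the bounds on $\ddot\gamma$. Now let $s>-1$. Add to $\gamma$ on $[s-|\eta|^{1/2},s]$ the affine function going from $0$ to $\eta$. Then \eqref{action} gives
\begin{equation}\label{super}
\psi(s,\gamma(s)+\eta)\le\psi(s,\gamma(s))+\eta\dot\gamma(s)+O(|\eta|^{3/2}).
\end{equation}
If $s<t$, a similar variation on $[s,s+|\eta|^{1/2}]$ gives the opposite inequality. In that case $\psi(s,\cdot)$ is differentiable at $\gamma(s)$, and $\dot\gamma(s)=a(s,\gamma(s)\pm)$. By \eqref{super}, every other characteristic reaching this point has the same velocity. This proves (b) at interior times, and the endpoints follow because $K$ has a closed graph.

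Finally, $q(r,\cdot)$ is nondecreasing. By (b), $\gamma_2-\gamma_1$ is therefore convex until it first vanishes, which gives (d).
\end{proof}

A subset $\cU$ of a strip $[t_0,t_1]\times\R$ is called \emph{backward invariant} if every characteristic ending in $\cU$ lies in $\cU$ for all times in $[t_0,t_1]$ at which it is defined. By (a), the points whose $t_0$-feet all belong to a given set form a backward invariant set. In the next two lemmas we identify a limit solution in a region without crossings, and along a shock.

\begin{lemma}\label{lem:class}
Let $(\Pi_y)_{y\in I}$ be a smooth family of polynomials of degree at most two, indexed by an interval. Assume that for $y\in I$ and $t_0\le t\le t_1$,
\[
\partial_y\Pi_y(t)>0,\qquad|\partial_y\Pi_y'(t)|\le C\,\partial_y\Pi_y(t),\qquad K(t_0,\Pi_y(t_0))=\{\Pi_y\}.
\]
Let $t\in[t_0,t_1]$, and let all $t_0$-feet of $(t,x)$ belong to $\{\Pi_y(t_0):y\in I\}$. Then $K(t,x)=\{\Pi_y\}$ for some $y\in I$, and every characteristic ending at $(t,x)$ coincides with $\Pi_y$ on $[t_0,t]$.
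\end{lemma}
\begin{proof}
Suppose that the assertion holds up to time $t'$, and let $t'<t\le t'+1/(2C)$. Each $t'$-foot of $(t,x)$ is a point $\Pi_y(t')$ with velocity $\Pi_y'(t')$. Proposition \ref{prop:char}(d) excludes two different feet. So there is only one, and (c) gives $K(t,x)=\{\Pi_y\}$. In particular $x=\Pi_y(t)$. The same argument applies to the intermediate points of each characteristic. Finitely many such steps complete the proof.
\end{proof}

\begin{lemma}\label{lem:shock}
Let $-1<t_0<t_1$, and let $\cU\subset[t_0,t_1]\times\R$ be backward invariant. Assume that characteristics in $\cU$ have speed at most $M$, and that $\cU$ contains a neighbourhood in the strip of the triangle $|x-x_0|\le M(t-t_0)$. Let $\cK_\pm\subset\R^2$ be compact convex sets such that $W(K(t_0,x))\subset\cK_\pm$ whenever $(t_0,x)\in\cU$ and $\pm(x-x_0)>0$. Assume that
\begin{equation}\label{lax}
\min_{\cK_-}(v+2tq)>\max_{\cK_+}(v+2tq),\qquad t_0\le t\le t_1 .
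\end{equation}
Then there is a Lipschitz curve $s$ with $s(t_0)=x_0$ and the following properties. If $(t,x)\in\cU$ and $\pm(x-s(t))>0$, then every $t_0$-foot $x'$ of $(t,x)$ satisfies $\pm(x'-x_0)>0$, and so $W(K(t,x))\subset\cK_\pm$. Moreover, almost everywhere,
\begin{equation}\label{RH}
\dot s=\tfrac12(a_-+a_+),\qquad a_\pm(t)=a(t,s(t)\pm).
\end{equation}
\end{lemma}
\begin{proof}
Consider the characteristics that end in $\cU$ after time $t_0$. None of them passes through $(t_0,x_0)$, because $a(t_0,\cdot)$ jumps there. We call them left or right according to the sign of $\gamma(t_0)-x_0$. Let $c>0$ be the least difference between the two sides of \eqref{lax}. At time $t_0$, the velocity of any left characteristic exceeds that of any right one by at least $c$.

Let $t^*\le t_1$ be the supremum of the times up to which every left characteristic is strictly faster than every right one. Take $r<t^*$ and a characteristic $\gamma$ that continues beyond $r$. All characteristics ending at $(r,\gamma(r))$ have the same velocity, so they are of the same type as $\gamma$. By Proposition \ref{prop:char}(b) and (c), $\dot\gamma(r)=v+2rq$ for some $(v,q)$ in the corresponding set $\cK_\pm$. Thus the difference of velocities is at least $c$ up to time $t^*$. Since velocities are uniformly Lipschitz in time, $t^*=t_1$, and the inequality holds at $t_1$ too.

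It follows that a left and a right characteristic can meet only at a common endpoint. At a fixed time $t$, every endpoint of a left characteristic therefore lies to the left of, or at, every endpoint of a right one. On a closed interval slightly larger than the section of the triangle, the two sets of endpoints are closed and nonempty, and they cover the interval. Hence they have exactly one common point $s(t)$. At earlier times $s$ lies between a left and a right characteristic ending at $(t,s(t))$, so it is Lipschitz. Formula \eqref{RH} is the Rankine--Hugoniot condition for \eqref{balance}.
\end{proof}

\section{The construction of the initial condition}\label{sec:data}
We will define polynomials
\[
\Pi_y(t)=\alpha(y)+v(y)t+q(y)t^2,\qquad y\in\R,
\]
and put $W_0(\Pi_y(-1))=(v(y),q(y))$. We call $y$ a label. For $|y|\le1/2$ we take $q(y)=y$.

Let $\lambda=1/100$ and $t_k=1/k!$. There is one stage for each $k\ge k_0$, where $k_0$ is a large absolute constant. All constants $c$, $C$, including those in $O(\cdot)$, are absolute and independent of $k_0$, which we increase finitely many times without comment.

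Stage $k$ is described in \emph{$k$-units}: time is measured in units of $t_k$, labels and $q$ in units of $\lambda^k$, and length in units of $\lambda^kt_k^2$. This change of units preserves the form of $\Pi_y$ and all the conclusions of Section \ref{sec:char}. At stage $k$ we write
\[
\eps=\frac1k,\quad\mu=\frac1{k+1},\quad\ell=1-\eps^3,\quad\rho=\eps^{10},\quad h=\eps^{16},\quad\delta=\eps^{30}.
\]
Expressed in $k$-units, the units of time, length and velocity of stage $k+1$ are $\mu$, $\lambda\mu^2$ and $\lambda\mu$.

Let $\cl z=\min\{1,\max\{0,z\}\}$. The velocity in a model fan issuing from $(1,-1/8)$ is
\[
F(t,x)=2(t-1)\cl\frac{x+1/8}{(t-1)^2},\qquad t>1 .
\]
For $1/8\le t\le3/4$, the model fan of stage $k+1$ reads in $k$-units
\begin{equation}\label{fk}
f_k(t,x)=2\lambda(t-\mu)\cl r_k(t,x),\qquad r_k(t,x)=\frac{x+\lambda\mu^2/8}{\lambda(t-\mu)^2}.
\end{equation}
For $0\le t<1/8$ we put $f_k(t,x)=2\lambda(t-\mu)$. The model shock is the solution on $[0,3/4]$ of
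\begin{equation}\label{model}
\dot{\bar s}_k=\tfrac12f_k(t,\bar s_k)+\ell(t-1),\qquad\bar s_k(3/4)=-\tfrac18+\tfrac\ell{32}.
\end{equation}
We put $b_k=\bar s_k(0)$. Since $\frac12\int_0^{3/4}|f_k|\,dt\le0.003$, we have $|b_k-3/8|\le0.004$. In the original units this position is $B_k=\lambda^kt_k^2b_k$.

Fix a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$ and $\zeta'>0$ on $(0,1)$. Fix also $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$. The parameters of the construction are the phases $\omega=(\omega_k)_{k\ge k_0}$, $\omega_k\in\R/2\pi\mathbb Z$. They form a compact metrisable space $\Omega$ in the product topology.

In $k$-units, the \emph{stream} of stage $k$ is the interval of labels $[\ell-\delta,1+\delta]$. On its \emph{core} $[\ell,1]$ we put $\sigma=(2y-1-\ell)/\eps^3\in[-1,1]$ and
\begin{equation}\label{core}
\Pi_y(t)=-\tfrac18+h\sigma+h\chi(\sigma)\sin(\omega_k+k^2\sigma)\,(t-1)+y(t-1)^2 .
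\end{equation}
Thus
\begin{equation}\label{Jcore}
\partial_y\Pi_y(t)=2\eps^{13}+O(\eps^{11})(t-1)+(t-1)^2 .
\end{equation}
On the two \emph{margins} $[\ell-\delta,\ell]$ and $[1,1+\delta]$ we put $z=\operatorname{dist}(y,[\ell,1])/\delta$ and continue $\Pi_y$ by
\begin{equation}\label{margin}
\partial_y\Pi_y(t)=(t-1+\zeta(z))^2+2\eps^{13}(1-\zeta(z))+c_\pm\delta^{-1}\zeta'(z).
\end{equation}
The constants $c_\pm$ are chosen so that the values of $\alpha$ at the ends of the stream are $B_k$ and $B_{k-1}$ in the original units. In $k$-units this means
\[
\alpha(\ell-\delta)=b_k,\qquad\alpha(1+\delta)=100k^2b_{k-1}.
\]
We have $0<c_\pm\le Ck^2$, because $\Pi_\ell(0)$ and $\Pi_1(0)$ equal $7/8+O(\eps)$.

The following properties are immediate. In the interior of the stream, $\partial_y\Pi_y(t)>0$ for all $t$. At its ends, all derivatives of $\alpha$ and $v$ vanish. Finally,
\begin{equation}\label{vel}
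\Pi_y'(t)=\Pi_y'(1)+2y(t-1),\qquad
|\Pi'_y(1)|\le\begin{cases}h&\text{on the core},\\2\delta&\text{on the margins}.\end{cases}
\end{equation}

Between the streams of stages $k+1$ and $k$ we put $\alpha=b_k$. There we let $v$ decrease, by a rescaled copy of $\zeta$, from its value $-2\lambda\mu+O(\delta)$ at the left end to its value $-2\ell+O(\delta)$ at the right end. These labels focus at time $0$ and create the shock of stage $k$.

We return to the original units. To the right of the stream of stage $k_0$ we keep $\alpha$ and $v$ constant. For $y\le0$ we put $v=0$ and
\begin{equation}\label{ramp}
\alpha(y)=-\sum_{k\ge k_0}3t_{k-1}^2\,\zeta\big(2k^{30}\lambda^{-k}|y|-1\big).
\end{equation}
We extend $q$ to a smooth nondecreasing function with $|q|\le1$, constant on each component of $\{|y|\ge1\}$. Lastly we add to $\alpha$ a fixed smooth function which vanishes on $[-1/4,1/4]$, has positive derivative outside this interval, and has derivative $1$ for $|y|\ge1$.

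\begin{lemma}\label{lem:smooth}
The function $W_0=W_0^\omega$ belongs to $C_b^\infty$ and depends continuously on $\omega\in\Omega$ in the uniform norm. Its first component is nonincreasing with values in $[-1,0]$, and its second component is nondecreasing with values in $[-1,1]$.
\end{lemma}
\begin{proof}
The pieces match to infinite order. In $k$-units, the derivatives of order $j\ge0$ of $\alpha$ and $v$ on the labels of stage $k$ are bounded by $C_jk^{C_j}$. In the original units they are therefore bounded by $C_jk^{C_j}100^{jk}/k!$, which tends to $0$ as $k\to\infty$. For the same reason, the series \eqref{ramp} converges with all its derivatives. Hence $\alpha$ and $v$ are smooth, are flat at $0$, and depend continuously on $\omega$ in every $C^j$ norm on bounded intervals.

By \eqref{Jcore} and \eqref{margin}, we have $\alpha'\ge0$, $v'\le0$, $q'\ge0$ and $\alpha'+q'>0$. So $y\mapsto\Pi_y(-1)$ is a diffeomorphism of $\R$, and it is affine for large $|y|$. The assertions follow.
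\end{proof}

\section{The evolution of the stages}\label{sec:stage}
In this section we fix $\omega$ and an arbitrary limit solution with initial condition $W_0^\omega$, and we assume $k>k_0$. We will prove \eqref{intro}.

For $t<0$ we have $\partial_y\Pi_y(t)=\alpha'+|v'||t|+q't^2$. Lemma \ref{lem:class} therefore applies on $[-1,t_1]$ for every $t_1<0$, and all characteristics coincide with some $\Pi_y$ up to time $0$. By Proposition \ref{prop:char}(c),
\begin{equation}\label{zero}
K(0,x)\subset\conv\{\Pi_y:\alpha(y)=x\}.
\end{equation}
In the original units, let
\begin{gather*}
\cR_k=\{(t,x):0\le t\le t_{k-1},\ x\ge t^2-2t_{k-1}^2\},\\
\cU_k=\{(t,x)\in\cR_k:\text{all $0$-feet of $(t,x)$ are smaller than }B_{k-1}\}.
\end{gather*}

\begin{lemma}\label{lem:conf}
The set $\cU_k$ is backward invariant, and in $k$-units it has the following properties.
\begin{enumerate}
\item[(i)] On $\cU_k$ we have $W(K)\subset\conv\{W(\Pi_y):-\delta\le y\le1+\delta\}$. In particular, characteristics in $\cU_k$ have speed at most $5$ for $t\le2$.
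\item[(ii)] $\cU_k$ contains $[0,2]\times[-20,20]$.
\item[(iii)] If all $0$-feet of $(t,x)\in\cU_k$ exceed $b_k$, then $K(t,x)=\{\Pi_y\}$ for a label $y$ of the stream.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the original units. Since $v\le0$ and $q\le1$, characteristics satisfy $\dot\gamma\le2t$ for $t\ge0$. Hence $\cR_k$ and $\cU_k$ are backward invariant. By \eqref{ramp} and \eqref{zero}, the $0$-feet of points of $\cR_k$ involve only labels greater than $-\delta\lambda^k$. This gives (i), and also $q\ge-\delta\lambda^k$ on $\cR_k$.

Let $\gamma$ end in $\cR_k$ at a time $t\le2t_k$, and suppose that $\gamma(0)\ge B_{k-1}$. Let $j\in[k_0,k-1]$ be the least index with $B_j\le\gamma(0)$. Then
\[
\gamma(0)\ge\lambda^jt_j^2/3,\qquad\dot\gamma(0)\ge-3\lambda^jt_j,\qquad\ddot\gamma\ge-2\delta\lambda^k,\qquad t\le2t_j/k .
\]
Hence $\gamma(t)\ge\lambda^jt_j^2/4$, which is at least $25k^2$ in $k$-units. This proves (ii).

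In (iii) the feet form a compact subset of $(B_k,B_{k-1})$. So \eqref{zero} and Lemma \ref{lem:class} apply, with $I$ a compact interval in the interior of the stream.
\end{proof}

From now on we work in $k$-units, and we put $\cK_0=\{0\}\times[-\delta,0]$.

\begin{lemma}\label{lem:sk}
There is a Lipschitz curve $s_k$ on $[0,1-\rho]$, with $s_k(0)=b_k$, which satisfies \eqref{RH} and has the following properties.
\begin{enumerate}
\item[(i)] Points of $\cU_k$ to the right of $s_k$ have all their $0$-feet greater than $b_k$. Points to the left have all their $0$-feet smaller than $b_k$, and for $t\ge3/4$ they satisfy $W(K)\subset\cK_0$.
\item[(ii)] For $t\le3/4$ we have $-\eps\le a_-\le2\lambda t+\eps$, $a_+=2\ell(t-1)+O(\delta)$ and
\begin{equation}\label{crude}
\big|s_k(t)+\tfrac18-\tfrac12(1-t)^2\big|\le\tfrac1{100}.
\end{equation}
\item[(iii)] Put $\xi_k=s_k(3/4)-\bar s_k(3/4)$ and $e=|\xi_k|+h$. Then $|\xi_k|\le1/100$ and
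\begin{equation}\label{xstar}
x_*:=s_k(1-\rho)=-\tfrac18+\xi_k+O(\eps^3e).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cK_-$ be the convex hull of the values $W(\Pi_y)$ for labels between $-\delta$ and the end of the stream of stage $k+1$. Let $\cK_+$ be the convex hull of the values on the stream of stage $k$. For $0\le t\le1$ we have
\[
-\eps\le v+2tq\le2\lambda t+\eps\ \text{ on }\cK_-,\qquad
v+2tq=2\ell(t-1)+O(\eps^3|t-1|+h)\ \text{ on }\cK_+ .
\]
By Lemma \ref{lem:conf}, we can apply Lemma \ref{lem:shock} on $[0,3/4]$ with $x_0=b_k$. Integrating \eqref{RH} gives \eqref{crude} and the bound on $\xi_k$, since the total error is at most $0.004+0.003+O(\eps)$.

By \eqref{crude}, $s_k(t)$ is smaller than $\Pi_\ell(t)=-\frac18-h+\ell(1-t)^2$ for $t\le3/4$. The state on the right of the shock thus comes from the left margin, and \eqref{vel} gives the formula for $a_+$.

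We have $s_k(3/4)<-0.08$, and characteristics to the left of $s_k$ have velocity at least $-\eps$. So at time $3/4$ all points of $\cU_k$ to the left of $s_k$ have negative $0$-feet, and $W(K)\subset\cK_0$ there. Since $\rho\gg h$, Lemma \ref{lem:shock} applies again on $[3/4,1-\rho]$, with $\cK_0$ in place of $\cK_-$. This proves (i) and (ii).

For $t\ge3/4$ put $\tau=t-1$. Then $a_-=O(\delta)$. As long as the state on the right comes from the left margin,
\[
s_k(t)=-\tfrac18+\xi_k+\tfrac12\ell\tau^2+O(\delta).
\]
Comparison with $\Pi_\ell$ shows that this remains the case while $\tau^2\ge3e$. During the remaining time, $\dot s_k=\ell\tau+O(\eps^3|\tau|+h)$. Therefore
\[
x_*=-\tfrac18+\xi_k+O(\eps^3e+h\sqrt e+\rho^2).
\]
Since $e\ge h$, this gives \eqref{xstar}.
\end{proof}

The next lemma describes the fan into which the shock opens. We define the phase
\[
\vartheta_k=\omega_k+k^{18}\xi_k .
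\]

\begin{lemma}\label{lem:fan}
Let $(t,x)\in\cU_k$ with $\tau=t-1\ge k/10$. Put $r=(x+1/8)/\tau^2$ and let $P\in K(t,x)$. Then
\begin{equation}\label{fan1}
|P'(t)-F(t,x)|\le C(h+\eps|\xi_k|).
\end{equation}
If in addition $|\xi_k|\le h/4$, then
\begin{equation}\label{fan2}
P'(t)-F(t,x)=\begin{cases}-hr\sin\vartheta_k+O(\eps h)&\text{if }\eps\le r\le1-\eps,\\O(\eps h)&\text{if }r\notin[-\eps,1+\eps].\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1. The solution at time $1+\rho$.} The point $x_*$ is a jump point of $a(1-\rho,\cdot)$, so it is not a foot of any later point. Hence, after time $1-\rho$, the values of $W(K)$ on $\cU_k$ lie in $\conv(\cK_0\cup\cK_+)$. The corresponding polynomials satisfy $|P'(1)|\le h$ and $-\delta\le q\le1+\delta$. In particular, for $|t-1|\le\rho$ the speed is at most $3\rho$, and $|P(t)-P(1)|\le2\rho^2$.

Let $y^\sharp$ be the label of the stream with $\Pi_{y^\sharp}(1)=x_*+20\rho^2$, and put $x^\sharp=\Pi_{y^\sharp}(1+\rho)$. Let $\cK_*$ be the convex hull of $\cK_0$ and of the values $W(\Pi_y)$ for those labels of the stream which satisfy
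\begin{equation}\label{sample}
|\Pi_y(1)-x_*|\le20\rho^2 .
\end{equation}
Between the times $1-\rho$ and $1+\rho$ a characteristic in $\cU_k$ moves by at most $6\rho^2$. Using Lemmas \ref{lem:conf}(iii) and \ref{lem:sk}(i), we obtain at points $(1+\rho,x')\in\cU_k$:
\begin{itemize}
\item $W(K)\subset\cK_0$ if $x'<x_*-6\rho^2$;
\item $W(K)\subset\cK_*$ if $x'\le x^\sharp$;
\item $K=\{\Pi_y\}$ with $y\ge y^\sharp$ if $x'\ge x^\sharp$.
\end{itemize}
By \eqref{Jcore}, \eqref{margin} and \eqref{vel}, the velocity $\Pi_y'(1+\rho)$ is positive and increasing along the stream. Here we use $\rho\gg\eps^{11}$. Consequently, all velocities in $\cU_k$ at time $1+\rho$ are at least $-3\delta$. They are nonpositive to the left of $x_*-6\rho^2$, and the velocity at any point $x'\ge x^\sharp$ is at least as large as every velocity to its left.

\emph{Step 2. Later times.} We apply Proposition \ref{prop:char}(d) to the $(1+\rho)$-feet of $(t,x)$, recalling that $t\le k$. A foot in $[x^\sharp,\infty)$ must be the only foot. If one foot is smaller than $x_*-6\rho^2$, then no other foot exceeds it by more than $3k\delta\le\rho^2$. So either all feet are smaller than $x_*-6\rho^2$, or all lie in $[x_*-7\rho^2,x^\sharp]$, or there is a single foot to the right of $x^\sharp$. By Proposition \ref{prop:char}(c), one of the following holds:
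\begin{enumerate}
\item[(L)] $W(P)\in\cK_0$ and $P(1)\le x_*$;
\item[(M)] $W(P)\in\cK_*$ and $P(1)=x_*+O(\rho^2)$;
\item[(R)] $P=\Pi_y$ for a label $y\ge y^\sharp$ of the stream.
\end{enumerate}

\emph{Step 3. Comparison with the model fan.} Let $q$ be the leading coefficient of $P$. Since $P(t)=x$,
\begin{equation}\label{rq}
r=q+\frac{P'(1)}\tau+\frac{P(1)+1/8}{\tau^2},\qquad P'(t)-F(t,x)=P'(1)+2\tau(q-\cl r).
\end{equation}
In case (M), and in case (R) with $y\le1$, \eqref{xstar} gives $|P(1)+1/8|\le Ce$. Therefore
\[
|r-q|\le h/\tau+Ce/\tau^2,\qquad|P'(t)-F(t,x)|\le C(h+\eps e).
\]
In case (L) we have $q=O(\delta)$, $P'(1)=O(\delta)$ and $r\le C\delta+Ce/\tau^2$. In case (R) with $y>1$ we have $q=1+O(\delta)$, $P'(1)=O(\delta)$ and $r\ge1-C\delta$. In these two cases
\[
|P'(t)-F(t,x)|\le C(k\delta+\eps e).
\]
This proves \eqref{fan1}.

Now let $|\xi_k|\le h/4$, so that $e\le2h$. If $r\notin[-\eps,1+\eps]$, only the last two cases are possible, which gives the second line of \eqref{fan2}. If $\eps\le r\le1-\eps$, only case (M) is possible, and \eqref{rq} gives
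\[
P'(t)-F(t,x)=-P'(1)+O(\eps h).
\]
By \eqref{xstar} and \eqref{core}, the labels in \eqref{sample} lie in the core and have $\sigma=\xi_k/h+O(\eps^3)$. For these labels $\chi(\sigma)=1$, $y=1+O(\eps^3)$ and
\[
\Pi_y'(1)=h\sin(\omega_k+k^2\sigma)=h\sin\vartheta_k+O(\eps h).
\]
The expression $P'(1)-qh\sin\vartheta_k$ is a linear function of $W(P)$. It is $O(\eps h)$ at these labels and on $\cK_0$, hence on $\cK_*$. As $q=r+O(h)$, the first line of \eqref{fan2} follows.
\end{proof}

\begin{proposition}\label{prop:rec}
There are absolute constants $c,C>0$ such that, for every limit solution and every $k>k_0$,
\[
\big|k^{18}\xi_k+kA_k\sin\vartheta_{k+1}\big|\le C
\]
for some number $A_k\in[c,C]$, which may depend on the solution.
\end{proposition}
\begin{proof}
For $t\le3/4$ put $E(t)=a_-(t)-f_k(t,s_k(t))$.

If $t<1/8$, then $s_k(t)>0.24$ by \eqref{crude}. The points just to the left of $s_k(t)$ have their $0$-feet in $(0.2,b_k)$, and these feet come from the right margin of stage $k+1$. Hence $E=O(\delta)$.

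If $1/8\le t\le3/4$, then the points just to the left of $s_k(t)$ belong to $\cU_{k+1}$, by Lemma \ref{lem:sk}(i). Lemma \ref{lem:fan}, at stage $k+1$, applies to them with $r=r_k(t,x)$. After the change of units, \eqref{fan1} gives
\begin{equation}\label{E}
|E(t)|\le C\eps(h+\eps|\xi_{k+1}|).
\end{equation}

By \eqref{RH}, \eqref{model} and Lemma \ref{lem:sk}(ii), the difference $z=s_k-\bar s_k$ satisfies
\[
\dot z=gz+\tfrac12E+O(\delta),\qquad z(0)=0 .
\]
Here $0\le g\le10$, since $0\le\partial_xf_k\le20$. Consequently
\begin{equation}\label{duhamel}
\xi_k=\frac12\int_{1/8}^{3/4}G(t)E(t)\,dt+O(\delta),\qquad1\le G\le C .
\end{equation}
Together with \eqref{E}, this gives $|\xi_k|\le Ck^{-17}+Ck^{-2}|\xi_{k+1}|$. We iterate this inequality nine times and use $|\xi_{k+9}|\le1$. The result is $|\xi_k|\le Ck^{-17}$ for all $k>k_0$. In particular, \eqref{fan2} is available at stage $k+1$.

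Put $r(t)=r_k(t,s_k(t))$. By Lemma \ref{lem:sk}(ii) we have $r(1/8)>2$, $r(3/4)<-2$ and $-2\le\dot s_k\le-1/5$. Since
\[
\dot r=\frac{\dot s_k}{\lambda(t-\mu)^2}-\frac{2r}{t-\mu},
\]
it follows that $-C\le\dot r\le-1$ whenever $|r|\le2$. So $r$ crosses $[-2,2]$ exactly once, and it stays within distance $\eps$ of $\{0,1\}$ for a time $O(\eps)$. We use \eqref{E} at those times and \eqref{fan2} at all others. Then \eqref{duhamel} becomes
\[
\xi_k=-\frac\lambda2(k+1)^{-17}\sin\vartheta_{k+1}\int_{\{0<r<1\}}G(t)r(t)\,dt+O(k^{-18}).
\]
The integral lies between two positive absolute constants, and the proof is complete.
\end{proof}

\section{The nonexistence of the vanishing viscosity limit}
Let $W^{\nu,\omega}$ be the solution of \eqref{red} with initial condition $W_0^\omega$. By the strong maximum principle, its second component $q^{\nu,\omega}$ is strictly increasing in $x$ for $t>-1$. We can therefore define $\xi_k^\nu(\omega)$, in $k$-units, by
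\[
q^{\nu,\omega}\big(\tfrac34,\ \bar s_k(\tfrac34)+\xi_k^\nu(\omega)\big)=\tfrac12 ,
\]
and we put $\vartheta_k^\nu=\omega_k+k^{18}\xi_k^\nu$. By Proposition \ref{prop:wp} and Lemma \ref{lem:smooth}, $\xi_k^\nu$ is continuous on $\Omega$ for fixed $\nu$.

If $\nu_n\to0$ and $\omega^n\to\omega$, then a subsequence of $W^{\nu_n,\omega^n}$ defines a limit solution. By Lemma \ref{lem:sk}(i), at time $3/4$ its component $q$ jumps at $s_k(3/4)$ from a nonpositive value to a value greater than $1/2$. Hence, along that subsequence,
\begin{equation}\label{conv}
\xi_k^{\nu_n}(\omega^n)\to\xi_k\qquad\text{for every }k>k_0 .
\end{equation}

\begin{theorem}\label{thm:reduced}
Let $m=k_0+1$. For all $\omega$ in a dense $G_\delta$ subset of $\Omega$, every number in $[-\pi,\pi]$ is a limit point of $m^{18}\xi_m^\nu(\omega)$ as $\nu\searrow0$.
\end{theorem}
\begin{proof}
Fix $n>m$. We claim that for all sufficiently small $\nu$, all $\omega\in\Omega$ and all $m\le k<n$,
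\begin{equation}\label{stretch}
\sin\vartheta^\nu_{k+1}=\pm1\quad\Longrightarrow\quad\mp k^{18}\xi_k^\nu>\pi .
\end{equation}
Otherwise, the compactness of $\Omega$ and \eqref{conv} give a limit solution with $\sin\vartheta_{k+1}=\pm1$ and $\mp k^{18}\xi_k\le\pi$ for some such $k$. This contradicts Proposition \ref{prop:rec}, once $k_0$ is so large that $ck_0>C+\pi$.

Take such a $\nu$. Freeze all the phases except $\omega_n$, and let $\omega_n$ run over $\R$. The function $\vartheta_n^\nu$ is the sum of $\omega_n$ and a continuous periodic function of $\omega_n$, so it takes all real values. Let $m\le k<n$, and suppose that the range of $\vartheta_{k+1}^\nu$ contains a closed interval of length $2\pi$. By \eqref{stretch} and the intermediate value theorem, the range of $k^{18}\xi_k^\nu$ contains $[-\pi,\pi]$. Since $\omega_k$ is frozen, the range of $\vartheta_k^\nu$ contains a closed interval of length $2\pi$ too. By downward induction, $m^{18}\xi_m^\nu$ takes every value in $[-\pi,\pi]$.

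For rational $p\in[-\pi,\pi]$ and $j\ge1$, let
\[
\Omega_{p,j}=\{\omega:\ |m^{18}\xi_m^\nu(\omega)-p|<1/j\text{ for some }\nu<1/j\}.
\]
This set is open. We have just shown that, for every $n>m$, any $\omega$ can be moved into it by changing only $\omega_n$. Hence it is dense in the product topology. By Baire's theorem the intersection of all the sets $\Omega_{p,j}$ is a dense $G_\delta$, and its elements have the required property.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:plane}
There exist $u_0\in C_c^\infty(\R^2,\R^2)$ and a disc $B$ such that the solutions $u^\nu$ of \eqref{burgers} have the following property. For every $p\in[-\pi,\pi]$ there is a sequence $\nu_n\searrow0$ along which $u^{\nu_n}$ converges in $C([0,2];L^1(B))$ to a limit $u^{(p)}$, and these limits are pairwise distinct. In particular, $u^\nu$ has no limit in $\mathcal D'((0,2)\times\R^2)$ as $\nu\searrow0$.
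\end{theorem}
\begin{proof}
Let $\beta=1/(16C_0)$ and $\kappa=1+\beta^2t^2$. Choose $\omega$ as in Theorem \ref{thm:reduced}, and let $U^\nu$ be given by \eqref{U} with $W=W^{\nu,\omega}$. The function $U^\nu(-1,\cdot)$ is smooth and does not depend on $\nu$. On $[-1,1]\times B(0,2R)$ we have
\[
|U^\nu|\le H:=2\beta R+2+\beta^{-1}.
\]
Choose $R>8C_0(2+\beta^{-1})$, so that $R/2>2C_0H$. Let $u_0$ be the product of $U^\nu(-1,\cdot)$ and a smooth cut-off function with values in $[0,1]$, equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$. By Lemmas \ref{lem:red} and \ref{lem:loc},
\[
u^\nu(t,x)-U^\nu(t-1,x)\to0\quad\text{uniformly on }[0,2]\times B,\qquad B=B(0,R/2).
\]

Given $p$, choose $\nu_n\searrow0$ such that $m^{18}\xi_m^{\nu_n}(\omega)\to p$ and $W^{\nu_n,\omega}$ defines a limit solution. Then $u^{\nu_n}$ converges in $C([0,2];L^1(B))$, and by \eqref{conv} the limit solution has $\xi_m=p/m^{18}$. At time $1+3t_m/4$, the second component of $u^{(p)}$ is a nondecreasing function of $\theta$. It jumps from nonpositive values to values greater than $\lambda^m/(2\beta)$ across the line
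\[
\theta=\lambda^mt_m^2\big(\bar s_m(3/4)+p/m^{18}\big).
\]
These lines meet $B$, and they are different for different $p$. Hence the limits are pairwise distinct. Since they are continuous in time with values in $L^1(B)$, they are also distinct as distributions.
\end{proof}

\begin{corollary}\label{cor:torus}
Let $\bar u\in C^\infty(\mathbb T^2,\R^2)$ and $\eta>0$. There exists $u_0\in C^\infty(\mathbb T^2,\R^2)$ with $\|u_0-\bar u\|_\infty<\eta$ such that the solutions of \eqref{burgers} have no limit in $\mathcal D'((0,\eta)\times\mathbb T^2)$ as $\nu\searrow0$.
\end{corollary}
\begin{proof}
After changing $\bar u$ by less than $\eta/2$, we may assume that it equals a constant vector $b$ on a small disc $B(0,r)$. Let $u_*$ and $u_*^\nu$ be the initial condition and the solutions from Theorem \ref{thm:plane}. Choose $\eta'>0$ with $\eta'\|u_*\|_\infty<\eta/2$. For small $l>0$ put $u_0=\bar u+\eta'u_*(\cdot/l)$, where the second term is extended periodically. The function
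\[
\tilde u^\nu(t,x)=b+\eta'u_*^{\nu/(\eta'l)}\big(\eta't/l,\ (x-bt)/l\big)
\]
solves the Burgers equation with viscosity $\nu$, and it has the same initial values as $u^\nu$ on $B(0,r)$. Put $T=2l/\eta'$. If $l$ is small enough, then $T<\eta$, and Lemma \ref{lem:loc} shows that $u^\nu-\tilde u^\nu\to0$ uniformly on $[0,T]\times B(0,r/2)$. For small $l$ this cylinder contains the image of $[0,2]\times B$, on which $\tilde u^\nu$ has no limit.
\end{proof}

\begin{remark}
The solutions constructed here are strongly compact in the region considered, and all the shocks we followed are compressive and satisfy the Rankine--Hugoniot condition. What fails is the uniqueness of the limit. Relation \eqref{intro} leaves the values of $\vartheta_k$ at infinite depth undetermined, and the proof uses no information about the stages at which viscosity is still important.
\end{remark}

The construction needs infinitely many stages accumulating at a flat point, so it leaves the following problem open.

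\begin{question}
Does the vanishing viscosity limit of \eqref{burgers} exist for real analytic initial conditions on $\mathbb T^2$, or for initial conditions that are generic in the $C^\infty$ topology?
\end{question}

\end{document}
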